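\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Mtheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\def\cx{\mathbb{C}}
\def\rl{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}
\def\rd{\mathrm{d}}
\def\del{\partial}
\def\delbar{\overline{\partial}}
\def\YM{\mathrm{YM}}
\def\SU{\mathrm{SU}}
\def\SO{\mathrm{SO}}
\def\ad{\mathrm{ad}}
\def\Hess{\mathrm{Hess}}
\def\Vol{\mathrm{Vol}}
\def\vol{\mathrm{vol}}

\title[Stable Yang--Mills connections that are not instantons]{Stable Yang--Mills connections on Calabi--Yau manifolds that are not instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}
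\keywords{Yang--Mills connections, stability, Calabi--Yau manifolds, bifurcation theory}
\subjclass[2020]{53C07, 58E15, 58J55, 32Q25}

\begin{document}

\begin{abstract}
	We show that, in every complex dimension $n \geqslant 2$, there is a compact manifold with holonomy $\SU(n)$ that carries an irreducible, stable Yang--Mills connection which is not an instanton and does not even define a holomorphic structure. For $n \geqslant 3$ the connections are strictly stable, and they bifurcate from reducible ones near a complex structure at which the cohomology of a line bundle jumps. On K3 surfaces they are absolute minimizers. In particular, the theorem of Bourguignon and Lawson for homogeneous $4$-manifolds does not extend to hyperk\"ahler ones.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X, g)$ be a closed, oriented, Riemannian manifold and let $P$ be a principal $\SU(2)$- or $\SO(3)$-bundle over $X$. We give $\mathfrak{su}(2)$ the norm $|\xi|^2 = - 2 \, \mathrm{tr} (\xi^2)$. The \emph{Yang--Mills energy} of a connection $\nabla$ on $P$ is
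\begin{equation}
	\YM (\nabla) = \int_X |F_\nabla|^2 \ \vol_g,
\end{equation}
and its critical points, the solutions of $\rd_\nabla^* F_\nabla = 0$, are the \emph{Yang--Mills connections}. Such a connection is \emph{stable} if the second variation of the energy is nonnegative. It is \emph{strictly stable} if, in addition, the second variation vanishes only on the infinitesimal gauge transformations $\rd_\nabla \xi$. We call a connection \emph{irreducible} if its holonomy is the whole structure group. When $X$ is simply connected, every other connection has its holonomy inside a circle, and we call it \emph{reducible}.

The standard source of stable connections is Chern--Weil theory. In dimension four
\begin{equation}
	\| F_\nabla^+ \|^2 - \| F_\nabla^- \|^2 = 4 \pi^2 \, p_1 (\ad P) [X], \label{eq:CW}
\end{equation}
where, as everywhere below, unmarked norms and inner products are those of $L^2$. On a K\"ahler manifold
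\begin{equation}
	\YM (\nabla) = 4 \| F_\nabla^{0, 2} \|^2 + \| \Lambda F_\nabla \|^2 + C, \label{eq:kahler}
\end{equation}
where $C$ depends only on $P$ and the K\"ahler class. Hence self-dual and anti-self-dual connections minimize the energy, and so do Hermitian Yang--Mills connections, which satisfy $F_\nabla^{0, 2} = 0$ and $\Lambda F_\nabla = 0$. We refer to all of these as \emph{instantons}.

\smallskip

The converse problem goes back to Bourguignon and Lawson \cite{BL81}: \emph{is every irreducible, stable Yang--Mills connection an instanton?} They proved that the answer is yes for $\SU(2)$-connections on compact, oriented, homogeneous $4$-manifolds. Stern \cite{S10} extended their work to larger structure groups; see also the recent paper \cite{GX26} for $S^4$. The irreducible solutions that are not instantons found on $S^4$, $S^2 \times S^2$, and $S^1 \times S^3$ in \cite{SSU89,SS92,W91} are therefore all unstable.

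Stern also took up the problem on Calabi--Yau threefolds. There the first thing to decide is whether a local minimizer must be \emph{integrable}, that is, satisfy $F_\nabla^{0, 2} = 0$ and so define a holomorphic structure. If the holonomy of $X$ is $\SU(n)$ with $n \geqslant 3$, then $h^{2, 0} = 0$, so even the reducible Yang--Mills connections are integrable. The positive results of Stern \cite{S10} and Huang \cite{H17} on threefolds require an additional hypothesis on the curvature. As far as we know, neither a proof without such a hypothesis nor a counterexample was available on any manifold with holonomy $\SU(n)$, including K3 surfaces. The parallel problem for minimal surfaces in K3 surfaces has a negative answer, by work of Micallef and Wolfson \cite{MW06}; see also Foscolo \cite{F19}.

\smallskip

In this paper we answer both questions in the negative, for holonomy $\SU(n)$ and every $n \geqslant 2$.

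\medskip

\subsection*{Summary of main results}

Our first theorem is proved by bifurcation from a reducible connection.

\begin{Mtheorem}
	\label{Mtheorem:CY}
	For every $n \geqslant 3$ there is a compact, simply connected, Ricci-flat K\"ahler manifold of complex dimension $n$, with holonomy $\SU(n)$, that carries an irreducible, strictly stable Yang--Mills $\SU(2)$-connection $\nabla$ with
	\begin{equation}
		F_\nabla^{0, 2} \neq 0 \quad \text{and} \quad \Lambda F_\nabla \neq 0.
	\end{equation}
	The manifold is a hypersurface of multidegree $(2, \ldots, 2)$ in $(\P^1)^{n + 1}$.

	A connection with the same properties exists on a simply connected K\"ahler surface, and there it is neither self-dual nor anti-self-dual.
\end{Mtheorem}

The surface in Main Theorem \ref{Mtheorem:CY} is not Ricci-flat. The Ricci-flat case in dimension four is covered by our second theorem, in which the connections are absolute minimizers.

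\begin{Mtheorem}
	\label{Mtheorem:K3}
	For every $\epsilon > 0$ there are a hyperk\"ahler metric $g$ on the K3 surface and an $\SO(3)$-bundle $P$ with the following properties. For $g$, and for every Riemannian metric sufficiently $C^0$-close to $g$, the infimum of the Yang--Mills energy on $P$ is attained and is less than $\epsilon$. Every minimizer $\nabla$ is irreducible and satisfies
	\begin{equation}
		\| F_\nabla^+ \| = \| F_\nabla^- \| > 0.
	\end{equation}
	If the metric is hyperk\"ahler, then $\nabla$ is not integrable for any parallel complex structure.
\end{Mtheorem}

\begin{remark}
	In both theorems the bundle does admit integrable connections, as it is associated to a holomorphic line bundle (in Main Theorem \ref{Mtheorem:K3}, for one of the parallel complex structures of $g$). We do not claim that the connections of Main Theorem \ref{Mtheorem:CY} are absolute minimizers, and we do not settle the corresponding problem for holonomy $\mathrm{G}_2$ or $\mathrm{Spin}(7)$.
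\end{remark}

The scheme of the proof is that of Nagy and Oliveira \cite{NO22}, who produce solutions of the Ginzburg--Landau equations out of the normal phase. They eliminate the abelian gauge field, perform a Lyapunov--Schmidt reduction onto an eigenspace of a Laplacian, and solve the reduced equation without assuming that the eigenvalue is simple. For us the order parameter is the off-diagonal part of the connection, and the coupling constant is the degree of a line bundle. Since we want stable solutions, we replace their Euler characteristic argument by a minimization. This requires the quartic term of the reduced energy to be positive, which cannot be checked by computation on a Calabi--Yau metric. We get the sign from \eqref{eq:kahler}, by arranging that the bifurcation happens very close to a reducible instanton.

Several ingredients have their origin in physics. The reduced energy is a version of the Fayet--Iliopoulos potential for supersymmetry breaking \cite{FI74}. Line bundles with jumping cohomology, on hypersurfaces of the kind that we use, appear in the work of Anderson, Gray, Lukas, and Ovrut \cite{AGLO11,AGLO13} on holomorphic bundles that fail to deform. The test connection for Main Theorem \ref{Mtheorem:K3} is built from the Nielsen--Olesen mode \cite{NiO78}. The idea of working near a Kummer orbifold is also present in \cite{MW06}.

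\medskip

\subsection*{Organization of the paper}

Section \ref{sec:YM_theory} expands the energy around a reducible connection. In Section \ref{sec:bifurcation} we prove a bifurcation theorem for families of K\"ahler manifolds and deduce Main Theorem \ref{Mtheorem:CY} from it. Main Theorem \ref{Mtheorem:K3} is proved in Section \ref{ss:K3}.

\bigskip

\section{Yang--Mills theory near reducible connections}
\label{sec:YM_theory}

Let $N$ be a Hermitian line bundle over $X$ whose real first Chern class is nonzero. Let $P_N$ be the $\SO(3)$-bundle with $\ad P_N = \underline{\rl} \oplus N$. If $N = L^2$, then $P_N$ lifts to the $\SU(2)$-bundle of $L \oplus L^{- 1}$, and everything below applies equally to the lift. Fix a unitary connection on $N$ such that $\varphi \coloneqq i F$ is harmonic. It induces a reducible Yang--Mills connection $\nabla^0$ on $P_N$, whose exterior covariant derivative we denote by $\rd_0$.

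Any other connection can be written as
\begin{equation}
	\nabla = \nabla^0 + A, \qquad A = (b, a) \coloneqq \frac{1}{2} \begin{pmatrix} - i b & a \\ - \overline{a} & i b \end{pmatrix}, \qquad b \in \Omega^1, \quad a \in \Omega^1 (N).
\end{equation}
In the same notation its curvature is $(\Phi, \Psi)$, where
\begin{equation}
	\Phi = \varphi + \rd b - \tfrac{i}{2} \, a \wedge \overline{a}, \qquad \Psi = \rd_0 a - i b \wedge a, \label{eq:curvature}
\end{equation}
and $\YM (\nabla) = \| \Phi \|^2 + \| \Psi \|^2$. We work with the \emph{gauge fixed energy}
\begin{equation}
	\cE (A) \coloneqq \YM (\nabla^0 + A) - \YM (\nabla^0) + \| \rd_0^* A \|^2.
\end{equation}
It is invariant under the circle action $(b, a) \mapsto (b, e^{i \theta} a)$. As $\varphi$ is orthogonal to exact forms, \eqref{eq:curvature} gives the identity
\begin{equation}
	\cE (b, a) = \cH (a) + \cQ (b, a) + \| b \wedge a \|^2, \label{eq:expansion}
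\end{equation}
where
\begin{align}
	\cH (a)		&\coloneqq \| \rd_0 a \|^2 + \| \rd_0^* a \|^2 - \langle \varphi, i a \wedge \overline{a} \rangle, \\
	\cQ (b, a)	&\coloneqq \| \rd b - \tfrac{i}{2} \, a \wedge \overline{a} \|^2 + \| \rd^* b \|^2 - 2 \, \mathrm{Re} \langle \rd_0 a, i b \wedge a \rangle.
\end{align}
In particular, the quadratic part of $\cE$ at the origin is $\langle \Delta b, b \rangle + \cH (a)$.

\smallskip

For the rest of this section $X$ is simply connected. The Hodge Laplacian $\Delta$ is then invertible on $1$-forms, and we can eliminate $b$ from $\cQ$. Indeed,
\begin{equation*}
	\cQ (b, a) = \langle \Delta b, b \rangle - 2 \langle b, j (a) \rangle + \tfrac{1}{4} \| a \wedge \overline{a} \|^2,
\end{equation*}
where $j (a)$ is a real $1$-form that is bilinear in $a$ and $\nabla^0 a$. Therefore
\begin{equation}
	q (a) \coloneqq \min_b \cQ (b, a) = \tfrac{1}{4} \| a \wedge \overline{a} \|^2 - \langle \Delta^{- 1} j (a), j (a) \rangle. \label{eq:q}
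\end{equation}
The function $q$ is homogeneous of degree four in $a$, and it depends continuously on $(g, \nabla^0, a)$ in the smooth topology.

The first lemma translates statements about $\cE$ into statements about $\YM$. We fix a H\"older exponent $\alpha \in (0, 1)$.

\begin{lemma}
	\label{lemma:gauge}
	Let $A = (b, a)$ be a critical point of $\cE$ with $a \neq 0$ and with sufficiently small $C^{2, \alpha}$-norm. Then $\nabla = \nabla^0 + A$ is a smooth, irreducible Yang--Mills connection. If $\Hess_A \, \cE$ is nonnegative, then $\nabla$ is stable. If, moreover, the null space of $\Hess_A \, \cE$ is one dimensional, then $\nabla$ is strictly stable. The required smallness is locally uniform in $(g, \nabla^0)$.
\end{lemma}

\begin{proof}
	The Euler--Lagrange equation of $\cE$ is semilinear and elliptic, so $A$ is smooth. Since $\varphi \neq 0$, the $\nabla^0$-parallel sections of $\ad P_N$ are the multiples of $\sigma \coloneqq (1, 0)$. Thus the operator
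	\begin{equation}
		\rd_0^* \rd_\nabla : \sigma^\perp \cap C^{2, \alpha} \rightarrow \sigma^\perp \cap C^{0, \alpha} \label{eq:FP}
	\end{equation}
	is an isomorphism when $A = 0$, and hence also when $A$ is small. By elliptic regularity it is then a bijection on the smooth sections in $\sigma^\perp$.

	The derivative of $\YM$ at $\nabla$ vanishes in the directions $\rd_\nabla \xi$. Hence $\langle \rd_0^* A, \rd_0^* \rd_\nabla \xi \rangle = 0$ for all $\xi$. As $\rd_0^* A \in \sigma^\perp$ and \eqref{eq:FP} is onto, we get $\rd_0^* A = 0$. It follows that $\nabla$ is a critical point of $\YM$ and that
	\begin{equation}
		\Hess_A \, \cE (v) = \Hess_\nabla \, \YM (v) + 2 \| \rd_0^* v \|^2. \label{eq:hessians}
	\end{equation}

	Note that $\rd_\nabla \sigma = [A, \sigma] = \pm (0, i a)$ is nonzero and lies in the kernel of $\rd_0^*$. Suppose that $c \sigma + \xi$ is $\nabla$-parallel, with $c \in \rl$ and $\xi \in \sigma^\perp$. Then $\rd_0^* \rd_\nabla \xi = 0$, so $\xi = 0$, and then $c = 0$. A reducible connection has a nonzero parallel section of the adjoint bundle, so $\nabla$ is irreducible.

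	Given any variation $v$, use \eqref{eq:FP} to find $\xi$ such that $v' = v + \rd_\nabla \xi$ satisfies $\rd_0^* v' = 0$. Infinitesimal gauge transformations lie in the null space of $\Hess_\nabla \, \YM$, so \eqref{eq:hessians} gives
	\begin{equation*}
		\Hess_\nabla \, \YM (v) = \Hess_\nabla \, \YM (v') = \Hess_A \, \cE (v').
	\end{equation*}
	This proves the claim on stability. Again by \eqref{eq:hessians}, the null space of $\Hess_A \, \cE$ contains $\rd_\nabla \sigma$. If it is spanned by this vector and $\Hess_\nabla \, \YM (v) = 0$, then $v' \in \rl \, \rd_\nabla \sigma$, and so $v$ is an infinitesimal gauge transformation.
\end{proof}

\smallskip

Now assume that $(X, g, \omega)$ is K\"ahler and that $c_1 (N)$ has type $(1, 1)$. Then $\varphi$ has type $(1, 1)$, so $\nabla^0$ defines a holomorphic structure on $N$. This structure is unique up to isomorphism, because $h^{0, 1} = 0$. The function $\Lambda \varphi$ is constant:
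\begin{equation}
	\Lambda \varphi = 2 \pi n \, \frac{c_1 (N) \cdot [\omega]^{n - 1}}{[\omega]^n}. \label{eq:slope}
\end{equation}

\begin{lemma}
	\label{lemma:kahler}
	Let $s \coloneqq - \Lambda \varphi$, and write $a = a' + a''$ with $a' \in \Omega^{1, 0} (N)$ and $a'' \in \Omega^{0, 1} (N)$. Then
	\begin{equation}
		\cH (a) = \langle (2 \Delta_{\delbar} - s) a'', a'' \rangle + \langle (2 \Delta_\del + s) a', a' \rangle. \label{eq:H_kahler}
	\end{equation}
	If $s = 0$ and $a \in \Omega^{0, 1} (N)$ is $\Delta_{\delbar}$-harmonic, then
	\begin{equation}
		q (a) \geqslant \frac{\| a \|^4}{4 \Vol (X, g)}. \label{eq:q_positive}
	\end{equation}
\end{lemma}

\begin{proof}
	In components, \eqref{eq:kahler} reads
	\begin{equation}
		\YM (\nabla) - C = 4 \| \Phi^{0, 2} \|^2 + 2 \| \Psi^{2, 0} \|^2 + 2 \| \Psi^{0, 2} \|^2 + \| \Lambda \Phi \|^2 + \| \Lambda \Psi \|^2. \label{eq:components}
	\end{equation}
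	We insert $A = (0, r a)$ and use $\Lambda (i a \wedge \overline{a}) = |a'|^2 - |a''|^2$. Comparing the coefficients of $r^2$, we find
	\begin{equation*}
		\cH (a) = 2 \| \del a' \|^2 + 2 \| \delbar a'' \|^2 + \| \Lambda \rd_0 a \|^2 + \| \rd_0^* a \|^2 + s \left( \| a' \|^2 - \| a'' \|^2 \right).
	\end{equation*}
	By the K\"ahler identities, $\Lambda \rd_0 a = i (\delbar^* a'' - \del^* a')$, while $\rd_0^* a = \delbar^* a'' + \del^* a'$. So the third and fourth terms add up to $2 \| \delbar^* a'' \|^2 + 2 \| \del^* a' \|^2$, which proves \eqref{eq:H_kahler}.

	For the second claim, note that $\YM (\nabla^0) = C$ and $\cH (a) = 0$. For every $b$, equations \eqref{eq:expansion} and \eqref{eq:components} yield
	\begin{equation*}
		r^4 \cQ (b, a) + r^6 \| b \wedge a \|^2 = \cE (r^2 b, r a) \geqslant \| \Lambda \Phi \|^2 = r^4 \left\| \Lambda \rd b + \tfrac{1}{2} |a|^2 \right\|^2.
	\end{equation*}
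	The function $\Lambda \rd b$ has integral zero. By the Cauchy--Schwarz inequality, the right hand side is thus at least $r^4 \| a \|^4 / (4 \Vol (X, g))$. Divide by $r^4$ and let $r \rightarrow 0$.
\end{proof}

We also need the following well-known fact.

\begin{lemma}
	\label{lemma:integrable}
	On a closed K\"ahler manifold, an irreducible Yang--Mills connection with $F_\nabla^{0, 2} = 0$ satisfies $\Lambda F_\nabla = 0$.
\end{lemma}

\begin{proof}
	The first variation of $\| F^{0, 2} \|^2$ vanishes at $\nabla$, so by \eqref{eq:kahler} that of $\| \Lambda F \|^2$ vanishes too. This says that $\rd_\nabla^* (\omega \otimes \Lambda F_\nabla) = 0$. As $\omega$ is parallel and nondegenerate, $\Lambda F_\nabla$ is a parallel section of the adjoint bundle, and hence zero.
\end{proof}

\bigskip

\section{Stable connections through bifurcations}
\label{sec:bifurcation}

We now vary both the complex structure and the K\"ahler metric. The reducible connection $\nabla^0$ and the functionals $\cE$, $\cH$, $\cQ$, and $q$ vary with them. We choose $\nabla^0$ to depend smoothly on the parameters, which is possible by Hodge theory.

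\begin{theorem}
	\label{theorem:branch}
	Let $X$ be a closed, simply connected manifold with a Hermitian line bundle $N$. Let $(J_t, g_{t, s})$, with $|t| \leqslant t_0$ and $|s| \leqslant s_0$, be a smooth family of K\"ahler structures on $X$, and write $X_t \coloneqq (X, J_t)$. Assume that
	\begin{enumerate}
		\item $c_1 (N)$ has type $(1, 1)$ on every $X_t$, and $\Lambda \varphi = - s$ for the metric $g_{t, s}$;
		\item $H^1 (X_0, N) \neq 0$, and $H^1 (X_t, N) = 0$ for $t \neq 0$.
	\end{enumerate}
	Then for each sufficiently small $t \neq 0$ there is $s_t \in (0, s_0)$ with the following property. For every $s > s_t$ sufficiently close to $s_t$, the bundle $P_N$ has an irreducible, stable Yang--Mills connection $\nabla^s$ for $g_{t, s}$, with
	\begin{equation*}
		F_{\nabla^s}^{0, 2} \neq 0 \quad \text{and} \quad \Lambda F_{\nabla^s} \neq 0.
	\end{equation*}
	As $s \searrow s_t$, these connections converge in $C^{2, \alpha}$ to the reducible connection $\nabla^0$. If $H^1 (X_0, N)$ is one dimensional, then they are strictly stable.
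\end{theorem}

\begin{proof}
	First we locate the bifurcation point. Let $\nu (t, s)$ be the lowest eigenvalue of $2 \Delta_{\delbar}$ on $\Omega^{0, 1} (N)$. It is a continuous function. By Hodge theory and assumption (2), we have $\nu (0, s) = 0$, and $\nu (t, s) > 0$ for $t \neq 0$. For small $t \neq 0$ we therefore have $\nu (t, s_0) < s_0$, and we define
	\begin{equation*}
		s_t \coloneqq \max \left\{ s \in [0, s_0] \ \middle| \ \nu (t, s) \geqslant s \right\}.
	\end{equation*}
	Then $s_t < s_0$ and $s_t = \nu (t, s_t) > 0$. Since $\nu (t, \cdot) \rightarrow 0$ uniformly as $t \rightarrow 0$, we also have $s_t \rightarrow 0$. By \eqref{eq:H_kahler}:
	\begin{itemize}
		\item at $(t, s_t)$ the form $\cH$ is nonnegative, and its null space is the lowest eigenspace $K_t \subset \Omega^{0, 1} (N)$ of $\Delta_{\delbar}$;
		\item at $(t, s)$, with $s_t < s \leqslant s_0$, the form $\cH$ takes negative values.
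	\end{itemize}

	Next we show that, for all small $t \neq 0$,
	\begin{equation}
		q > 0 \ \text{ on } K_t \setminus \{ 0 \}, \quad \text{and} \quad 1 \leqslant \dim_\cx K_t \leqslant \dim_\cx H^1 (X_0, N), \label{eq:K_t}
	\end{equation}
	where $q$ is computed at $(t, s_t)$. Let $t_k \rightarrow 0$ and let $x_k \in K_{t_k}$ have unit norm. The operators $\Delta_{\delbar}$ converge smoothly and the eigenvalues tend to zero. By elliptic estimates, a subsequence of $(x_k)$ converges smoothly to a harmonic $(0, 1)$-form of unit norm for $(J_0, g_{0, 0})$. By \eqref{eq:q_positive} and the continuity of $q$, the numbers $q (x_k)$ have a positive limit along this subsequence. This proves the first claim. The second follows by applying the same compactness argument to orthonormal sets.

	From now on we fix such a $t$ and write $K \coloneqq K_t$. We denote by $\cE_s$ the gauge fixed energy for $g_{t, s}$. Orthogonal complements and gradients are taken with respect to the real $L^2$-product of $g_{t, s_t}$.

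	The gradient of $\cE_s$ is a smooth map from $C^{2, \alpha}$ to $C^{0, \alpha}$, which depends smoothly on $s$ and vanishes at the origin. Its linearization at $(A, s) = (0, s_t)$ is a nonnegative, self-adjoint, elliptic operator with kernel $\{ 0 \} \oplus K \cong K$. By the implicit function theorem, for $x \in K$ small and $s$ near $s_t$ there is a unique small $w (x, s) \in K^\perp \cap C^{2, \alpha}$ such that the gradient of $\cE_s$ at $x + w (x, s)$ lies in $K$. The map $w$ is smooth and equivariant under the circle action, and
	\begin{equation}
		w (0, s) = 0, \qquad \| w (x, s_t) \|_{C^{2, \alpha}} = O (\| x \|^2). \label{eq:w}
	\end{equation}
	Define the reduced energy by
	\begin{equation*}
		\cR_s (x) \coloneqq \cE_s (x + w (x, s)).
	\end{equation*}
	If $x$ is a critical point of $\cR_s$, then $A = x + w (x, s)$ is a critical point of $\cE_s$. Differentiating the equation that defines $w$ shows that, for $y \in K$ and $v \in K^\perp$,
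	\begin{equation}
		\Hess_A \, \cE_s \big( y + D_x w (y) + v \big) = \Hess_x \, \cR_s (y) + \Hess_A \, \cE_s (v). \label{eq:schur}
	\end{equation}
	At $(A, s) = (0, s_t)$ the last term is bounded below by a positive multiple of $\| v \|_{L_1^2}^2$. As a bounded form on $L_1^2$, the Hessian depends continuously on $(A, s) \in C^{2, \alpha} \times \rl$. So the last term in \eqref{eq:schur} remains positive definite for $x$ small and $s$ near $s_t$.

	Now we minimize $\cR_s$. Write $x + w (x, s_t) = (b, a)$. By \eqref{eq:w}, we have $b = O (\| x \|^2)$ and $a = x + O (\| x \|^2)$ in $C^{2, \alpha}$. Using \eqref{eq:expansion}, the nonnegativity of $\cH$ at $s_t$, and then \eqref{eq:q} and \eqref{eq:K_t}, we get
	\begin{equation}
		\cR_{s_t} (x) \geqslant \cQ (b, a) = \cQ (b, x) + O (\| x \|^5) \geqslant q (x) + O (\| x \|^5) \geqslant c \| x \|^4, \label{eq:coercive}
	\end{equation}
	for some $c > 0$ and all $x$ in a small closed ball $B \subset K$ centered at the origin. Hence $\cR_s > 0$ on $\partial B$ for $s$ close to $s_t$. If also $s > s_t$, then $\Hess_0 \, \cE_s$ takes negative values, and by \eqref{eq:schur} so does $\Hess_0 \, \cR_s$. The origin is a critical point of $\cR_s$ with value zero. It follows that the minimum of $\cR_s$ over $B$ is negative, and that it is attained at an interior point $x_s \neq 0$. Since $\cR_s \rightarrow \cR_{s_t}$ uniformly on $B$, \eqref{eq:coercive} shows that $x_s \rightarrow 0$ as $s \searrow s_t$.

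	Let $A_s \coloneqq x_s + w (x_s, s)$ and $\nabla^s \coloneqq \nabla^0 + A_s$. Then $A_s$ is a critical point of $\cE_s$, it tends to zero in $C^{2, \alpha}$, and its off-diagonal part is nonzero. By \eqref{eq:schur}, its Hessian is nonnegative. Lemma \ref{lemma:gauge} shows that $\nabla^s$ is an irreducible, stable Yang--Mills connection. As $s \searrow s_t$, the section $\Lambda F_{\nabla^s}$ converges uniformly to $- s_t \sigma \neq 0$. So $\Lambda F_{\nabla^s} \neq 0$ for $s$ near $s_t$, and Lemma \ref{lemma:integrable} gives $F_{\nabla^s}^{0, 2} \neq 0$.

	Finally, let $H^1 (X_0, N)$ be one dimensional, so that $K \cong \cx$ by \eqref{eq:K_t}. By circle invariance, $\cR_s (x) = \rho (\| x \|^2, s)$ for a smooth function $\rho (u, s)$. The Hessian of $\cR_{s_t}$ vanishes at the origin, so $\partial_u \rho (0, s_t) = 0$, and then \eqref{eq:coercive} gives $\partial_u^2 \rho (0, s_t) > 0$. At the critical point $x_s$ we have $\partial_u \rho = 0$, and thus
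	\begin{equation*}
		\Hess_{x_s} \, \cR_s (y) = 4 \, \partial_u^2 \rho (\| x_s \|^2, s) \left( \mathrm{Re} \langle x_s, y \rangle \right)^2.
	\end{equation*}
	For $s$ near $s_t$ this form has a one dimensional null space. By \eqref{eq:schur} the same is true of $\Hess_{A_s} \, \cE_s$, and so $\nabla^s$ is strictly stable by Lemma \ref{lemma:gauge}.
\end{proof}

\smallskip

It remains to find families that satisfy the hypotheses of Theorem \ref{theorem:branch}.

\begin{proof}[Proof of Main Theorem \ref{Mtheorem:CY}]
	Let $Y \coloneqq Y' \times Y''$, where $Y' \coloneqq \P^1 \times \P^1$ and $Y'' \coloneqq (\P^1)^{n - 1}$. Let $h'$ and $h''$ be the sums of the hyperplane classes of the factors of $Y'$ and of $Y''$, respectively. We write $\cO (k, l)$ for the line bundle on $Y$ with class $k h' + l h''$, and we set
	\begin{equation*}
		(d, e) \coloneqq \begin{cases} (2, 2), & n \geqslant 3, \\ (3, 16), & n = 2. \end{cases}
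	\end{equation*}
	The sections of $\cO (d, e)$ form the space $U \otimes W = \mathrm{Hom} (U^*, W)$, where
	\begin{equation*}
		U \coloneqq H^0 (Y', \cO (d h')), \qquad W \coloneqq H^0 (Y'', \cO (e h'')).
	\end{equation*}
	The dimensions of $U$ and $W$ are $9$ and $3^{n - 1}$ when $n \geqslant 3$, and $16$ and $17$ when $n = 2$. In all cases $\dim U \leqslant \dim W$.

	Let $X \subset Y$ be a smooth hypersurface defined by $p \in U \otimes W$. It is simply connected by the Lefschetz theorem. Let $N$ be the restriction of $\cO (- 2, e)$ to $X$. Since $e$ is even, $N$ is a square, and so $P_N$ lifts to an $\SU(2)$-bundle. Consider the exact sequence
	\begin{equation*}
		0 \rightarrow \cO (- 2 - d, 0) \xrightarrow{\ p \ } \cO (- 2, e) \rightarrow N \rightarrow 0.
	\end{equation*}
	The canonical class of $Y'$ is $- 2 h'$. By the K\"unneth formula and Serre duality on $Y'$,
	\begin{equation*}
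		H^1 (Y, \cO (- 2, e)) = 0, \qquad H^2 (Y, \cO (- 2 - d, 0)) = U^*, \qquad H^2 (Y, \cO (- 2, e)) = W,
	\end{equation*}
	and multiplication by $p$ induces the map $p : U^* \rightarrow W$. Therefore
	\begin{equation}
		H^1 (X, N) \cong \ker (p : U^* \rightarrow W). \label{eq:jump}
	\end{equation}

	The image of $Y'$ in $\P (U^*)$ is a proper subvariety, so a general hyperplane $U_0 \subset U$ has no base points on $Y'$. Then $U_0 \otimes W$ has no base points on $Y$. By Bertini's theorem a general $p_0 \in U_0 \otimes W$ defines a smooth hypersurface. A general $p_0$ also has rank $\dim U_0$, so its kernel in $U^*$ is a line. Choose $p_1 \in U \otimes W$ that maps this line outside the image of $p_0$. For small real $t \neq 0$, the map $p_0 + t p_1$ is then injective. The hypersurfaces $X_t \coloneqq \{ p_0 + t p_1 = 0 \}$ are smooth for small $t$, and we identify them smoothly with one manifold. By \eqref{eq:jump}, assumption (2) of Theorem \ref{theorem:branch} holds, and $H^1 (X_0, N)$ is one dimensional.

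	For $u > 0$ consider the K\"ahler class $\kappa_u \coloneqq u h' + h''$. We use $(h')^3 = (h'')^n = 0$, and set $m \coloneqq (h')^2 (h'')^{n - 1} [Y] > 0$. For $n \geqslant 3$ we get
	\begin{equation*}
		c_1 (N) \cdot \kappa_u^{n - 1} [X_t] = 4 \left( (h'')^2 - (h')^2 \right) \kappa_u^{n - 1} [Y] = 4 m \left( \tbinom{n - 1}{2} u^2 - 1 \right),
	\end{equation*}
	and for $n = 2$ we get
	\begin{equation*}
		c_1 (N) \cdot \kappa_u [X_t] = (- 2 h' + 16 h'') (3 h' + 16 h'') \kappa_u [Y] = m (16 u - 6).
	\end{equation*}
	In both cases the result is independent of $t$ and has a simple zero at some $u_0 > 0$. By \eqref{eq:slope}, we can use $s = - \Lambda \varphi$ in place of $u$ as a parameter near $u_0$. Assumption (1) then holds for any smooth family of K\"ahler metrics in the classes $\kappa_{u (s)}$.

	When $n \geqslant 3$, the canonical bundle of $X_t$ is trivial, and we let $g_{t, s}$ be the unique Ricci-flat K\"ahler metric in $\kappa_{u (s)}$, given by Yau's theorem \cite{Y78}. It depends smoothly on $(t, s)$, by the implicit function theorem for the Monge--Amp\`ere equation. The manifold $X_t$ is simply connected and, by the Lefschetz theorem, it has no nonzero holomorphic $k$-forms for $0 < k < n$. By the decomposition theorem \cite{B83}, the holonomy of $g_{t, s}$ is $\SU(n)$. When $n = 2$, we let $g_{t, s}$ be the restriction of the product of round metrics in the class $\kappa_{u (s)}$.

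	Theorem \ref{theorem:branch} now provides the connections. When $n = 2$, we have $F_\nabla^+ \neq 0$ because $\Lambda F_\nabla \neq 0$. We also have $F_\nabla^- \neq 0$, by \eqref{eq:CW} and $c_1 (N)^2 [X_t] = - 256 < 0$.
\end{proof}

\medskip

\subsection{Absolute minimizers on K3 surfaces}
\label{ss:K3}

Theorem \ref{theorem:branch} does not apply to K3 surfaces: a nontrivial line bundle of degree zero has $h^0 = h^2 = 0$ there, so its $h^1$ is determined by the Riemann--Roch formula and cannot jump. In dimension four, however, minimizers exist, and it is enough to show that they have left the reducible locus. The same strategy is used for the Ginzburg--Landau energy in \cite[Section 3.1]{NO22}. We rely on two known results.

\begin{theorem}[Sedlacek \cite{Se82}]
	\label{theorem:sedlacek}
	Let $P$ be an $\SO(3)$-bundle over a closed, oriented, Riemannian $4$-manifold. There are an $\SO(3)$-bundle $P'$ with $w_2 (P') = w_2 (P)$ and a smooth Yang--Mills connection on $P'$ whose energy is at most the infimum of the energy on $P$.
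\end{theorem}

\begin{theorem}[Kummer construction; see \cite{LS94,D12}]
	\label{theorem:kummer}
	Let $T$ be a complex $2$-torus with a flat K\"ahler metric, and let $X$ be the K3 surface obtained as the minimal resolution of $T / \{ \pm 1 \}$. There is a sequence of Ricci-flat K\"ahler metrics $g_k$ on $X$ that converges to the flat metric, uniformly on compact subsets of the complement of the $16$ exceptional curves. Their K\"ahler classes $[\omega_k]$ converge to the pullback of the flat K\"ahler class.
\end{theorem}

\begin{proof}[Proof of Main Theorem \ref{Mtheorem:K3}]
	For $\delta \in (0, 1)$, let
	\begin{equation*}
		T \coloneqq T_1 \times T_2, \qquad T_1 \coloneqq \cx / (\Z + i \Z), \qquad T_2 \coloneqq \cx / (2 \Z + i \delta \Z),
	\end{equation*}
	with coordinates $z = x_1 + i x_2$ and $x_3 + i x_4$, and with the Euclidean metric. The orbifold $T / \{ \pm 1 \}$ has volume $\delta$. Let $X$ and $g_k$ be as in Theorem \ref{theorem:kummer}. The projection to $T_1$ induces a holomorphic map $X \rightarrow T_1 / \{ \pm 1 \} = \P^1$, which sends each exceptional curve to a point. Let $N$ be the pullback of the Hermitian line bundle $\cO (1)$, and let $P \coloneqq P_N$. The proper transform $S$ of $(T_1 \times \{ 0 \}) / \{ \pm 1 \}$ is a holomorphic section of $X \rightarrow \P^1$. Thus
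	\begin{equation*}
		S \cdot S = - 2, \qquad w_2 (P) [S] \neq 0, \qquad p_1 (\ad P) = c_1 (N)^2 = 0.
	\end{equation*}

	First we bound the energy of reducible connections from below. For any Riemannian metric on $X$, let $\eta$ be the harmonic form Poincar\'e dual to $S$. A reducible connection on $P$ comes from a connection on a line bundle $N'$ with $c_1 (N') \equiv w_2 (P) \bmod 2$, so $c_1 (N') [S]$ is odd. If $- i \varphi'$ is the curvature of $N'$, then $2 \pi \leqslant | \int_X \varphi' \wedge \eta | \leqslant \| \varphi' \| \| \eta \|$. Hence
	\begin{equation}
		\YM (\nabla) \geqslant \frac{4 \pi^2}{\| \eta \|^2} \quad \text{for every reducible connection $\nabla$ on $P$.} \label{eq:reducible_bound}
	\end{equation}
	For the metric $g_k$, the form $\eta$ has type $(1, 1)$, so its self-dual part is a constant multiple of $\omega_k$. As $k \rightarrow \infty$, we have $[\omega_k] \cdot S \rightarrow \tfrac{1}{2}$ and $[\omega_k]^2 \rightarrow 2 \delta$. Therefore
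	\begin{equation*}
		\| \eta \|^2 = - S \cdot S + 2 \| \eta^+ \|^2 = 2 + 2 \, \frac{([\omega_k] \cdot S)^2}{[\omega_k]^2} \longrightarrow 2 + \frac{1}{4 \delta},
	\end{equation*}
	and so
	\begin{equation}
		\frac{4 \pi^2}{\| \eta \|^2} \longrightarrow \frac{16 \pi^2 \delta}{1 + 8 \delta}. \label{eq:limit_bound}
	\end{equation}

	Next we construct a connection with less energy. Let $N_T$ be the pullback of $\cO (1)$ to $T$. The involution $- 1$ lifts canonically to $N_T$. The pullback of $\cO (1)$ to $T_1$ has degree two, and after multiplying its Hermitian metric by an even positive function we may assume that its curvature is constant. This rescaling does not change the isomorphism class of $N_T$ as an equivariant Hermitian bundle. So $N_T$ has an invariant unitary connection with
	\begin{equation*}
		\varphi = 4 \pi \, \rd x_1 \wedge \rd x_2,
	\end{equation*}
	and a nonzero invariant holomorphic section $\psi$ that depends only on $z$, obtained from a section of $\cO (1)$. Let
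	\begin{equation*}
		a \coloneqq \sin (\pi x_3) \, \psi \, \rd z \in \Omega^1 (N_T).
	\end{equation*}
	This form is invariant, because $\sin (\pi x_3)$ and $\rd z$ are both odd. Since $\psi$ is holomorphic,
	\begin{equation*}
		\rd_0 a = \pi \cos (\pi x_3) \, \psi \, \rd x_3 \wedge \rd z, \qquad i a \wedge \overline{a} = 2 \sin^2 (\pi x_3) \, |\psi|^2 \, \rd x_1 \wedge \rd x_2.
	\end{equation*}
	By \eqref{eq:curvature}, the energy of $\nabla^0 + (0, r a)$ on $T$ is
	\begin{equation*}
		\| \varphi \|^2 + r^2 (\pi^2 - 4 \pi) \| \psi \|^2 + \tfrac{r^4}{4} \| a \wedge \overline{a} \|^2.
	\end{equation*}
	All the fields are independent of $x_4$, so each term is proportional to $\delta$, and $\| \varphi \|^2 = 32 \pi^2 \delta$. As $\pi^2 < 4 \pi$, we can fix $r > 0$ and $\gamma \in (0, 1)$, both independent of $\delta$, such that the energy of this connection on $T / \{ \pm 1 \}$ equals $16 \pi^2 \delta (1 - \gamma)$. Now we choose $\delta \in (0, 1)$ so small that
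	\begin{equation}
		1 - \gamma < \frac{1}{1 + 8 \delta} \quad \text{and} \quad 16 \pi^2 \delta < \epsilon. \label{eq:delta}
	\end{equation}

	To transfer the connection to $X$, we use near each fixed point of the involution a trivialization that is pulled back from $\P^1$. In it the connection form is invariant under $x \mapsto - x$, where $x$ is a coordinate centered at the fixed point, and so it is $O (|x|)$. We multiply it by $\chi (|x| / \varrho)$, where $\chi$ is a fixed cutoff function that vanishes near $0$ and equals $1$ on $[1, \infty)$. The curvature stays bounded as $\varrho \rightarrow 0$, so the energy changes by $O (\varrho^4)$. The modified connection is invariant, and it is trivial near the fixed points in trivializations that extend over the exceptional curves. Hence it defines a smooth connection $\widetilde{\nabla}$ on $P$, whose curvature is supported away from these curves. Take $\varrho$ small and then $k$ large. By Theorem \ref{theorem:kummer}, \eqref{eq:limit_bound}, and \eqref{eq:delta}, the metric $g \coloneqq g_k$ satisfies
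	\begin{equation}
		\YM (\widetilde{\nabla}) < \frac{4 \pi^2}{\| \eta \|^2} < 16 \pi^2 \delta < \min \{ \epsilon, 16 \pi^2 \}. \label{eq:gap}
	\end{equation}
	The number $\| \eta \|$ is the least $L^2$-norm of a closed form in a fixed class, so it is $C^0$-continuous in the metric. The same is true of $\YM (\widetilde{\nabla})$. Thus \eqref{eq:gap} holds for all metrics $C^0$-close to $g$.

	Fix such a metric, and let $P'$ and its connection be given by Theorem \ref{theorem:sedlacek}. By \eqref{eq:CW} and \eqref{eq:gap}, we have $| p_1 (\ad P') [X] | < 4$. By the theorem of Dold and Whitney \cite{DW59}, $\SO(3)$-bundles over $X$ are classified by $w_2$ and $p_1$, and $w_2$ determines $p_1$ modulo $4$. Hence $p_1 (\ad P') = 0$ and $P' \cong P$. So the infimum of the energy on $P$ is attained, and it is less than $\epsilon$.

	Let $\nabla$ be any minimizer. By \eqref{eq:reducible_bound} and \eqref{eq:gap} it is irreducible, and in particular it is not flat. Since $p_1 (\ad P) = 0$, equation \eqref{eq:CW} gives $\| F_\nabla^+ \| = \| F_\nabla^- \| > 0$. Finally, suppose that the metric is hyperk\"ahler and that $F_\nabla^{0, 2} = 0$ for some parallel complex structure. Then $\Lambda F_\nabla = 0$ by Lemma \ref{lemma:integrable}. So $F_\nabla^+ = 0$, which is a contradiction.
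\end{proof}

\end{document}
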